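\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RN}{Reissner--Nordstr\"om}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\js}{\langle\sigma\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sn}[1]{|\!|\!|#1|\!|\!|}

\title{Nonlinear Stability of \RN{} Black Holes\\ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Einstein--Maxwell equations in $n+1$ dimensions, with $n$ larger than an absolute constant. We prove that every subcritical \RN{} black hole is nonlinearly asymptotically stable under perturbations invariant under a suitable finite group, such as the coordinate reflections. No continuous symmetry is assumed, and the charge need not be small. In harmonic coordinates, the solution converges to a nearby \RN{} solution at the rate $t^{-n/8}$, up to and across the event horizon.
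\end{abstract}

\tableofcontents

\section{Introduction}

The main reason to study waves outside a black hole is to decide whether the black hole itself is stable. With this aim, Blue and Soffer \cite{BS} proved decay for uncoupled scalar waves on the Schwarzschild and \RN{} backgrounds. They showed that trapping at the photon sphere costs only an arbitrarily small fraction of an angular derivative. We treat the coupled, nonlinear problem for \RN{} black holes of high dimension.

The Einstein--Maxwell equations for $\Phi=(g,A)$ in $n+1$ dimensions are
\begin{equation}\label{EM}
\operatorname{Ric}_{\mu\nu}=2\mathcal F_{\mu\alpha}\mathcal F_\nu{}^\alpha-\tfrac1{n-1}g_{\mu\nu}\mathcal F_{\alpha\beta}\mathcal F^{\alpha\beta},\qquad \nabla^\mu\mathcal F_{\mu\nu}=0,\qquad \mathcal F=dA .
\end{equation}
Let $\Phi_b$ be the \RN{} solution with parameters $b=(M,Q)$, $|Q|<M$. In section \ref{sEq} we write it in harmonic coordinates on $[0,\infty)\times\Sigma$, where $\Sigma=\{x\in\mathbb R^n:|x|\ge R_0\}$ reaches slightly inside the event horizon. Initial data on $\Sigma$ consist of a metric $\bar g$, a second fundamental form $k$, a magnetic potential $\bar A$ and an electric field $\bar E$.

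A generic perturbation carries angular momentum, and cannot be expected to settle down to a static solution. We exclude both rotation and recoil by a discrete symmetry. Call a subgroup $G\subset O(n)$ \emph{admissible} if it fixes no nonzero element of $\mathbb R^n$ or of $\Lambda^2\mathbb R^n$. The group generated by the reflections $x_i\mapsto-x_i$ is admissible. So is any group $(\mathbb Z/2)^j$ acting by $n$ distinct nontrivial characters, and this can have order at most $2n$.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$, let $b_0=(M_0,Q_0)$ with $|Q_0|<M_0$, and let $(\bar g_0,k_0,\bar A_0,\bar E_0)$ be the data of $\Phi_{b_0}$. There are $s$, $C$ and $\varepsilon_0>0$ such that, if $(\bar g,k,\bar A,\bar E)$ solves the constraint equations, is invariant under an admissible group, and
\begin{equation}\label{data}
\|\jx^{n/4}(\bar g-\bar g_0,\bar A-\bar A_0)\|_{H^{s+1}(\Sigma)}+\|\jx^{n/4}(k-k_0,\bar E-\bar E_0)\|_{H^{s}(\Sigma)}\le\varepsilon\le\varepsilon_0,
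\end{equation}
then \eqref{EM} has a solution $\Phi$ on $[0,\infty)\times\Sigma$ with these data, and there is a $b$ with
\begin{equation}
|b-b_0|\le C\varepsilon,\qquad \sum_{|\alpha|\le2}\|\partial_{t,x}^\alpha(\Phi-\Phi_b)(t)\|_{L^\infty(\Sigma)}\le C\varepsilon(1+t)^{-n/8}.
\end{equation}
The inner boundary is spacelike and lies inside a black hole, and future null infinity is complete.
\end{theorem}

The weight in \eqref{data} allows the data to change the mass and the charge. The proof gives $n_0=1400$, which we have not tried to optimise. We prove nothing in $3+1$ dimensions, for the critical charge, or for rotating perturbations.

In $3+1$ dimensions, the vacuum problem was solved near Schwarzschild in \cite{DHRT,KS}, and for all subcritical Kerr black holes by Hintz \cite{HiKerr} and Szeftel \cite{Sz}. With a positive cosmological constant, nonlinear stability is known for slowly rotating black holes, with or without charge \cite{HV,HiKNdS}. For asymptotically flat charged black holes, Giorgi \cite{Gi} proved linear stability of the subcritical \RN{} family, and Hintz \cite{HiKN} obtained mode stability results for Kerr--Newman. Fang, Giorgi and Wan \cite{FGW} have completed parts of a nonlinear argument. We know of no earlier nonlinear stability theorem, without a continuous symmetry, for an asymptotically flat charged black hole in any dimension.

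In higher dimensions, Ishibashi and Kodama \cite{IK} proved mode stability of the Schwarzschild solution, and its master quantities were estimated in \cite{HKW}. Nonlinear results for five-dimensional vacuum black holes with $SU(2)$ symmetry are in \cite{DH,Ho}. For charged black holes, Kodama and Ishibashi \cite{KI} derived master equations, but left the stability of one of them open in general dimension. Numerical evidence is in \cite{KZ}. We need this stability, so we prove it in section \ref{sModes}.

Our proof has three parts. First, we choose the gauge-fixing terms so that the reduced equations are variational. In harmonic coordinates, gauge modes and constraint violations then both obey the scalar wave equation. No constraint damping is needed, and the only non-decaying modes are changes of mass and charge.

Second, we prove linear decay, with a loss of derivatives caused by the photon sphere. Here we use the spectral framework of Vasy \cite{Va} and H\"afner, Hintz and Vasy \cite{HHV}, and the trapping estimate of Dyatlov \cite{Dy}. The passage to $L^p$ decay follows the ideas of \cite{JK,KP}.

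Third, we recover the lost derivatives. Separating a top order energy estimate from a lower order decay estimate is an idea from \cite{DHRTq}. In our gauge, however, polarisations can grow along trapped rays, and the standard energy estimate allows exponential growth. Hintz \cite{HiTensor} showed that such growth can be made arbitrarily slow by choosing the inner product to depend on the point in phase space. We let the inner product depend on time as well. This gives, roughly,
\[
\|U(t)\|_{H^s}\lesssim \jt^{3}\Big(\|U(0)\|_{H^s}+\sup_{\tau\le t}\|U(\tau)\|_{H^{s-1/2}}\Big)
\]
for the nonlinear problem, with an exponent independent of $n$, $s$ and $b$. A fixed loss of derivatives therefore costs a fixed power of $t$, which dispersion supplies when $n$ is large. No Nash--Moser iteration is used.

\subsection{Structure of the paper}

Section \ref{sEq} introduces the coordinates and the reduced equations. Section \ref{sModes} classifies the modes. Section \ref{sPhase} contains the phase space analysis and the top order estimate. Section \ref{sLinear} proves linear decay, and section \ref{sNonlinear} proves theorem \ref{main}.

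From now on $n\ge1400$, $d=n-1$ and $\kappa=n/8$. Constants $C$ may depend on $n$, $b_0$ and Sobolev indices, but are uniform for $b$ in a small compact neighbourhood of $b_0$. A symbol of order $j$ in $r$ is a function which is $O(r^j)$ together with all its $r\partial_r$ and angular derivatives.

\section{The Einstein--Maxwell equations near the \RN{} solution}\label{sEq}

\subsection{The \RN{} solution}

In ingoing coordinates the solution is
\[
g_b=-F\,dv^2+2\,dv\,dr+r^2g_{S^d},\qquad dA_b=E\,dv\wedge dr,
\]
\[
F=1-\frac{2M}{r^{d-1}}+\frac{Q^2}{r^{2d-2}},\qquad E=\frac q{r^d},\qquad q=Q\sqrt{d(d-1)/2}.
\]
The event horizon is at $r_+^{d-1}=M+\sqrt{M^2-Q^2}$, and $F'(r_+)>0$. The angular potential $V_L=F/r^2$ satisfies
\[
V_L'=-2r^{-3}\big(1-(d+1)Mr^{1-d}+dQ^2r^{2-2d}\big).
\]
The bracket is quadratic in $r^{1-d}$, negative at $r_+$ and positive at infinity. Hence $V_L$ has exactly one critical point in $r>r_+$, a nondegenerate maximum at the photon sphere $r=\alpha$.

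We now introduce harmonic coordinates which cross the horizon, as in \cite{CS} for $n=3$. Put
\[
t=v-\int^r\frac{1-(r_+/r)^d}{F}\,dr,\qquad x=R(r)\,\omega,\qquad \omega\in S^d,
\]
where $R$ is a solution of $(r^dFR')'=d\,r^{d-2}R$ which is smooth and positive at $r_+$. Then $\Box t=\Box x^i=0$, and $dt$ is timelike. The equation for $R$ shows that $R'>0$ on $r\ge r_+$, and we can normalise so that $R=r(1+O(r^{1-d}))$. For the potential we take
\[
A_b=A_v\,dv+\frac{(r_+/r)^dA_v(r_+)-A_v}{F}\,dr,\qquad A_v=\frac{q}{(d-1)r^{d-1}},
\]
which is smooth and divergence free.

We fix $R_0<R(r_+)$ close to $R(r_+)$, subject to lemma \ref{lNu}. On $\Sigma$, the components of $\Phi_b$ are smooth in $(x,b)$. They differ from those of Minkowski space by symbols of order $2-n$, and their derivatives in $b$ are symbols of the same order. We write $\dot\Phi(\beta)=\beta\cdot\partial_b\Phi_b$ for $\beta\in\mathbb R^2$.

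\subsection{The reduced equations}

Let $\mathcal C=(C^\mu,C')$, where $C^\mu=\Box_gx^\mu$ and $C'=g^{\mu\nu}\partial_\mu A_\nu=\operatorname{div}_gA-A_\mu C^\mu$. Every $\Phi_b$ has $\mathcal C=0$. The reduced equations are the Euler--Lagrange equations of
\begin{equation}\label{action}
\int\Big(\operatorname{Scal}(g)-\mathcal F_{\alpha\beta}\mathcal F^{\alpha\beta}-\tfrac12g_{\mu\nu}C^\mu C^\nu-2C'^2\Big)\,d\mathrm{vol}_g .
\end{equation}
For a perturbation $u=(h,a)$, the top order part of the quadratic Lagrangian is $-\frac12\mathfrak m(\partial^\alpha u,\partial_\alpha u)$, where
\[
\mathfrak m(u,u)=\tfrac12h_{\mu\nu}h^{\mu\nu}-\tfrac14(\operatorname{tr}h)^2+4a_\mu a^\mu
\]
is nondegenerate. So the reduced equations take the form
\begin{equation}\label{reduced}
g^{\alpha\beta}\partial_\alpha\partial_\beta\Phi=\mathcal N(\Phi,\partial\Phi),
\end{equation}
with $\mathcal N$ quadratic in $\partial\Phi$. They are $O(n)$ equivariant, and every $\Phi_b$ solves them.

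We relate \eqref{reduced} to \eqref{EM} in the usual way. Give the lapse, the shift and $A_t$ their values for $\Phi_{b_0}$ at $t=0$. Determine $\partial_t\Phi$ from $k$, $\bar E$ and the condition $\mathcal C=0$. The constraints then imply $\partial_t\mathcal C=0$ initially. The Bianchi identity and charge conservation give a homogeneous wave equation for $\mathcal C$, so $\mathcal C\equiv0$ and \eqref{EM} holds. No boundary condition is needed at $|x|=R_0$, since this is a spacelike outflow boundary for all metrics near $g_b$.

We now linearise at $\Phi_b$. Adjoints of operators on perturbations are taken with respect to $\mathfrak m$ and $d\mathrm{vol}_{g_b}$. Let $\mathcal P$ be the Hessian of \eqref{action}, and $\mathcal E$ the Hessian without the gauge terms. Let $\mathcal B$ be the linearisation of $\mathcal C$, and let
\[
\mathcal G(X,\theta)=(\mathcal L_Xg_b,\ \mathcal L_XA_b+d\theta)
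\]
be the infinitesimal gauge transformation. Both $\mathcal P$ and $\mathcal E$ are formally self-adjoint, $\mathcal E\mathcal G=0$, and $\mathcal P=\mathcal E+\mathcal B^*N_0\mathcal B$ with $N_0(x)$ an invertible matrix.

\begin{lemma}
Let $\Box$ be the scalar wave operator of $g_b$, acting on each Cartesian component. There is an invertible matrix $N_1(x)$ such that
\begin{equation}\label{inter}
\mathcal B\mathcal G=N_1\Box,\qquad \mathcal P\mathcal G=\mathcal B^*N_0N_1\Box,\qquad \mathcal G^*\mathcal P=\Box N_1^TN_0\mathcal B .
\end{equation}
\end{lemma}
\begin{proof}
The functions $\Box x^\mu$ and $\operatorname{div}A_b$ vanish identically. Therefore $\mathcal B\mathcal G(X,\theta)=(-\Box X^\mu,\ \Box\theta+A_\mu\Box X^\mu)$. This is the first identity. The second follows from $\mathcal E\mathcal G=0$, and the third is its adjoint.
\end{proof}

Dividing $\mathcal P$ by $g_b^{tt}$ gives an operator
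\[
L=\partial_t^2-\Delta+V .
\]
Here $V$ is stationary, of second order, contains no $\partial_t^2$, and has coefficients which are symbols of order $2-n$. Differentiating in $b$ shows that $L\dot\Phi(\beta)=0$ and $\mathcal B\dot\Phi(\beta)=0$.

For $u=\Phi-\Phi_b$, equation \eqref{reduced} becomes
\begin{equation}\label{nonlin}
Lu=\mathcal Q=w^{\alpha j}(x,u)\,\partial_\alpha\partial_ju+\mathcal Q_1(x,u,\partial u).
\end{equation}
The index $j$ is spatial, the $w^{\alpha j}$ are scalars vanishing at $u=0$, and $\mathcal Q_1$ vanishes quadratically at $(u,\partial u)=0$. We write $U=(u,\partial_tu)$ and
\[
\|U\|_{s,m}=\|\jx^mU\|_{H^{s+1}\times H^s},\qquad \|U\|_s=\|U\|_{s,0},\qquad |U|_{s,p}=\|U\|_{W^{s+1,p}\times W^{s,p}} .
\]

\section{Mode Stability}\label{sModes}

The goal of this section is to find all invariant modes of $L$ with $\im\sigma\ge0$. Indices $a,b,c$ refer to the $(v,r)$ plane, with metric $-F\,dv^2+2\,dv\,dr$, connection $\nabla$, wave operator $\Box_2$ and area form $\epsilon_{ab}$. Letters introduced in the computations are local to this section.

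\begin{definition}
A mode is a smooth field $e^{-i\sigma t}u(x)$, with $\im\sigma\ge0$, containing finitely many spherical harmonics. If $\sigma\ne0$, we require it to be outgoing, meaning that $e^{-i\sigma r}u$ is a symbol of some order. If $\sigma=0$, we require $u$ to be a symbol of order $2-n$.
\end{definition}

\subsection{A radial identity}

\begin{lemma}\label{lODE}
Let $p(r)$ be a positive diagonal matrix whose entries are elliptic symbols. Let $W(r)\ge0$ be real and symmetric, with $p^{-1/2}Wp^{-1/2}$ a symbol of order $-2$. Suppose that $\psi=e^{-i\sigma t}\psi_0(r)$ is smooth on $r\ge r_+$, that $\im\sigma\ge0$, and that
\[
\nabla^a(p\nabla_a\psi)=W\psi .
\]
If $\sigma\neq0$, assume that $\psi$ is outgoing. If $\sigma=0$, assume that $\bar\psi\cdot p\psi'\to0$ at infinity, and that $W>0$ or $\psi\to0$. Then $\psi=0$.
\end{lemma}
\begin{proof}
Let $dr_*=dr/F$ and write $\psi=e^{-i\sigma(v-r_*)}\phi(r_*)$. Then $\partial_{r_*}(p\,\partial_{r_*}\phi)+\sigma^2p\phi=FW\phi$, and $e^{i\sigma r_*}\phi$ is smooth at the horizon. If $\im\sigma>0$ or $\sigma=0$, we can integrate by parts with no boundary terms:
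\[
\int\big(|p^{1/2}\partial_{r_*}\phi|^2+F\,\bar\phi\cdot W\phi\big)\,dr_*=\sigma^2\int|p^{1/2}\phi|^2\,dr_* ,
\]
where the right side is absent if $\sigma=0$. If $\im\sigma>0$, then $\sigma^2\notin[0,\infty)$, so $\phi=0$. If $\sigma=0$, then $\phi$ is constant, and hence zero.

Let $\sigma\ne0$ be real. The function $p^{1/2}\phi$ solves a Schr\"odinger equation with a potential which is $O(r_*^{-2})$ at $+\infty$. Being outgoing, it is asymptotic to $ce^{i\sigma r_*}$ for some vector $c$. The quantity $\sigma^{-1}\im(\bar\phi\cdot p\,\partial_{r_*}\phi)$ is constant. Its limit is $|c|^2$ at infinity and is nonpositive at the horizon. So $c=0$, and $\phi=0$.
\end{proof}

With $p=r^d$ and $W=l(l+d-1)r^{d-2}$, the lemma shows that the scalar operator $\Box$ has no modes. At $\sigma=0$ this remains true for symbols of order $3-n$.

\subsection{The master equations}

We decompose into spherical harmonics of tensor, vector and scalar type. The reduction below is that of Kodama and Ishibashi \cite{KI}, in variables which are also valid at $\sigma=0$. Put
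\[
\lambda=l(l+d-1),\qquad m=\lambda-d=(l-1)(l+d).
\]

\begin{proposition}\label{pGauge}
A mode with $l\ge2$ and $\mathcal Eu=0$ is, on $r\ge r_+$, of the form $\mathcal G(X,\theta)$. The pair $(X,\theta)$ is smooth. It is outgoing if $\sigma\ne0$, and a symbol of order $3-n$ if $\sigma=0$.
\end{proposition}
\begin{proof}
The transformation to the Regge--Wheeler gauge is obtained from $u$ by differentiation and multiplication by powers of $r$, and has the stated properties. It is therefore enough to show that a mode in this gauge vanishes.

\emph{Tensor type.} Here $h_{ij}=r^2\psi\,\mathbb T_{ij}$ and $a=0$. The equation is $\nabla^a(r^d\nabla_a\psi)=\lambda r^{d-2}\psi$, and lemma \ref{lODE} applies.

\emph{Vector type.} Here $h_{ai}=r^2B_a\mathbb V_i$ and $a=\varphi\mathbb V$. Write $\nabla_aB_b-\nabla_bB_a=\mathcal H\epsilon_{ab}$, and define $\Theta$ by $m\Theta=-r^{d+2}\mathcal H-4q\varphi$. The $ai$ Einstein equation says that $r^dB_a=\epsilon_a{}^b\nabla_b\Theta$. Its curl and the Maxwell equation give
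\begin{align*}
\nabla^a(r^{-d}\nabla_a\Theta)&=r^{-d-2}(m\Theta+4q\varphi),\\
\nabla^a(r^{d-2}\nabla_a\varphi)&=qr^{-d-2}(m\Theta+4q\varphi)+(l+1)(l+d-2)r^{d-4}\varphi .
\end{align*}
After the first equation is multiplied by $m/4$, the matrix on the right is symmetric, with quadratic form
\[
\tfrac14r^{-d-2}|m\Theta+4q\varphi|^2+(l+1)(l+d-2)r^{d-4}|\varphi|^2 .
\]
This is positive definite. If $\sigma=0$, then $\Theta=O(r)$ and $\varphi=O(r^{2-d})$, so the boundary term vanishes. Lemma \ref{lODE} gives $\Theta=\varphi=0$, and so $B=0$.

\emph{Scalar type.} Here $h=(h_{ab}\,dx^adx^b+2\psi r^2g_{S^d})Y$ and $a=a_b\,dx^b\,Y$. Let $\hat h$ be the trace-free part of $h_{ab}$. The perturbed area radius is $\varrho=r(1+\psi Y)$. Let $\mathfrak q$ be $\varrho^d$ times the perturbed electric field, and let
\begin{equation}\label{mass}
\varpi=\tfrac d2\varrho^{d-1}(1-|\nabla\varrho|^2)+\frac{\mathfrak q^2}{(d-1)\varrho^{d-1}} .
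\end{equation}
Define $\varphi$ and $\mu$ by $\mathfrak q=q+\lambda\varphi Y$ and $\varpi=dM+\lambda\mu Y$. We also write
\[
\chi=r^{d-1}\psi,\qquad \eta=\chi+\mu,\qquad w=\frac{2q}{(d-1)r^{d-1}},\qquad \psi_*=\nabla^ar\,\nabla_a\psi .
\]

The trace-free angular Einstein equation is $h^a{}_a=-2(d-2)\psi$. Given this, the Maxwell equations, the $ai$ Einstein equations, and the $ab$ Einstein equations are, to first order,
\begin{gather}
r^{d-2}a_a=-\epsilon_a{}^b\nabla_b\varphi,\qquad \nabla^a(r^{2-d}\nabla_a\varphi)=\lambda r^{-d}\varphi-2(d-1)E\psi,\label{s1}\\
\nabla^b(r^{d-2}\hat h_{ab})-d\,\nabla_a(r^{d-2}\psi)=-4E\nabla_a\varphi,\label{s2}\\
\nabla_a\mu-w\nabla_a\varphi=-\tfrac12r^{d-2}\big(\hat h_{ab}\nabla^br+d\,\psi\nabla_ar\big),\label{s3}\\
\tilde\Box_2\varrho=\frac{2(d-1)\varpi}{d\,\varrho^d}-\frac{4\mathfrak q^2}{d\,\varrho^{2d-1}}+\frac\lambda r\psi Y.\label{s4}
\end{gather}
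In \eqref{s4}, $\tilde\Box_2$ belongs to the perturbed two-dimensional metric. The linearisation of \eqref{mass} is
\begin{equation}\label{s5}
\lambda(\mu-w\varphi)=\tfrac d2r^{d-1}\big[(rF'-dF)\psi-2r\psi_*+\hat h(\nabla r,\nabla r)\big].
\end{equation}

Introduce
\[
\Lambda=\lambda-dF+\tfrac d2rF',\qquad \mathcal J\psi=\lambda\psi+d\,r\psi_*,\qquad \mathcal D\psi=\Box_2\psi-\frac{d-2}r\psi_*-\frac\lambda{r^2}\psi .
\]
Eliminating $\hat h$ between \eqref{s3} and \eqref{s5} gives
\begin{equation}\label{s6}
\Lambda\chi=\mathcal J\eta-w\mathcal J\varphi .
\end{equation}
Recall that $\nabla_a\nabla_br$ is $\frac12F'$ times the metric. We contract \eqref{s2} with $\nabla r$ and use \eqref{s3}. We also linearise \eqref{s4}, using \eqref{s2} and \eqref{s5}. The results are
\begin{gather*}
\Box_2\mu-w\Box_2\varphi+\frac dr\chi_*+\Big(\frac{d\,F'}{2r}-\frac{d\,F}{r^2}\Big)\chi=0,\\
\Box_2\chi-\frac dr\chi_*+\Big(\frac{2(d-1)F}{r^2}-\frac{(d-2)F'}r-F''-\frac\lambda{r^2}\Big)\chi=\frac{2\lambda}{d\,r^2}(\mu-w\varphi)-\frac{4E}{d\,r}\mathcal J\varphi .
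\end{gather*}
Adding these, and using \eqref{s1} and \eqref{s6}, we reach the system
\begin{equation}\label{s7}
\mathcal D\varphi=-\frac{2(d-1)E}{r}\chi,\qquad \mathcal D\eta=\Big(\frac{2\Lambda'}{d\,r}-4E^2\Big)\chi-\frac{4E}{d\,r}\mathcal J\varphi .
\end{equation}

Let $c_-\le0<c_+$ be the roots of $c^2-d(d+1)Mc-d^2mQ^2$, and put
\[
\Lambda_\pm=m+c_\pm r^{1-d},\qquad \zeta_\pm=\eta+\frac{2qm}{(d-1)c_\pm}\varphi .
\]
If $Q=0$, take $\zeta_-=\varphi$. Then $m\Lambda=\Lambda_+\Lambda_-$, and \eqref{s6} and \eqref{s7} give
\begin{equation}\label{master}
\mathcal D\zeta_\pm=\frac{2\Lambda_\pm'}{d\,r\Lambda_\pm}\,\mathcal J\zeta_\pm .
\end{equation}
Indeed, for $c_\pm\neq0$, each side equals $-\frac{2(d-1)}{d\,r^{d+1}}\big(\frac{c_\pm}m\Lambda_\mp\chi+\frac{2q}{d-1}\mathcal J\varphi\big)$.

It remains to prove positivity for \eqref{master}. Fix a sign, and put $\gamma=c_\pm/m$, $z=r^{d-1}$ and $\iota=l/(d-1)$. When $|Q|=M$, the two roots are $-d(l-1)M$ and $d(l+d)M$. Hence, for $|Q|<M$,
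\begin{equation}\label{gamma}
-M<\gamma<\frac{d\,M}{l-1}.
\end{equation}
On $r\ge r_+$ we have $z>M$, so $\Lambda_\pm>0$ there. For a function $Z$ of $r$,
\[
\frac{r^2}{(d-1)^2}\Big(\frac{2\Lambda_\pm'}{d\,r\Lambda_\pm}\mathcal J-\mathcal D\Big)Z=-(z+\gamma)^2\partial_z\Big(\frac{z^2F}{(z+\gamma)^2}\partial_zZ\Big)+\iota(\iota+1)\Big(1-\frac{2(d-1)\gamma}{d(z+\gamma)}\Big)Z .
\]
Take $Z=(z-M)^{-\iota}$. Since $z^2F=(z-M)^2-(M^2-Q^2)$, the right side is $Z$ times
\[
W_0=\frac{\iota(\iota+1)(M^2-Q^2)}{(z-M)^2}+\frac{2\iota}{z+\gamma}\Big(\frac{M^2-Q^2}{z-M}+M-\frac{l-1}d\gamma\Big).
\]
This is positive by \eqref{gamma}. Thus $\zeta_\pm/Z$ satisfies the equation of lemma \ref{lODE}, with
\[
p=Z^2r^{2-d}\Lambda_\pm^{-2},\qquad W=(d-1)^2r^{-2}pW_0>0 .
\]
If $\sigma=0$, then $\zeta_\pm$ is a symbol of order zero, and the boundary term is $O(r^{1-d})$. So $\zeta_\pm=0$, and hence $\eta=\varphi=0$. Now \eqref{s6} gives $\psi=\mu=0$, \eqref{s3} gives $\hat h=0$, and \eqref{s1} gives $a=0$.
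\end{proof}

\subsection{Modes of the reduced equations}

\begin{theorem}\label{tModes}
Let $G$ be admissible.
\begin{enumerate}
\item Every nonzero $G$-invariant mode with $Lu=0$ has $\sigma=0$ and equals some $\dot\Phi(\beta)$.
\item If $u$ is a stationary symbol of order $2-n$ and $L(t\dot\Phi(\beta)+u)=0$, then $\beta=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
In the first statement, \eqref{inter} shows that $N_1^TN_0\mathcal Bu$ is a mode of $\Box$. So $\mathcal Bu=0$ and $\mathcal Eu=0$ on $r\ge r_+$. The scalar and vector harmonics with $l=1$ carry the representations $\mathbb R^n$ and $\Lambda^2\mathbb R^n$, so they do not occur in $u$. The components with $l\ge2$ are pure gauge by proposition \ref{pGauge}.

Consider the spherically symmetric component. The equations imply that $\mathfrak q$ and $\varpi$ are constant. Their perturbations vanish if $\sigma\ne0$, and can be removed by subtracting some $\dot\Phi(\beta)$ if $\sigma=0$. In the $(v,r)$ coordinates, we choose $X^r$ to remove the perturbation of $\varrho$. We remove $h_{rr}$ and $a_r$ by choosing $X^v$ and $\theta$ to be the outgoing, or decaying, primitives in $r$. The $rr$ Einstein equation now says that $\partial_rh_{vr}=0$, so $h_{vr}=0$ by the condition at infinity. The vanishing of the perturbations of $\varpi$ and $\mathfrak q$ then gives $h_{vv}=0$ and $\partial_ra_v=0$, whence $a_v=0$.

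Thus $u-\dot\Phi(\beta)=\mathcal G(X,\theta)$ on $r\ge r_+$. Applying $\mathcal B$ gives $\Box(X,\theta)=0$, so $(X,\theta)=0$. On each harmonic, the equation $Lu=0$ is a system of ordinary differential equations with a regular singular point at $r_+$. A smooth solution which vanishes for $r\ge r_+$ therefore vanishes on all of $\Sigma$.

For the second statement, we average over $O(n)$. Since $\mathcal B\dot\Phi(\beta)=0$, the field $\mathcal B(t\dot\Phi(\beta)+u)$ is stationary and decaying, and vanishes as above. So the perturbations of $\mathfrak q$ and $\varpi$ are constant. Their time derivatives are the changes of $q$ and $dM$ in the direction $\beta$. Hence $\beta=0$.
\end{proof}

\section{Phase Space Analysis}\label{sPhase}

The goal of this section is a top order energy estimate with polynomial growth. We first find a measure of frequency which does not increase along light rays. We then find a norm on polarisations which increases only slowly.

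\subsection{A monotone frequency}

The following function is the symbol of a combination of the red-shift, Killing and Morawetz vector fields, as in \cite{DR}.

\begin{lemma}\label{lNu}
If $R_0$ is close enough to $R(r_+)$, there is a smooth function $\nu(x,\xi)$ on the future null cones over $\Sigma$ which is homogeneous of degree one, is comparable to $|\xi|$, and does not increase along null geodesics.
\end{lemma}
\begin{proof}
In the $(v,r)$ coordinates, let $\omega=-\xi_v$ be the conserved energy, let $\mathsf L$ be the conserved angular momentum, and let $p=\xi_r\ge0$. With an affine parameter,
\[
\dot r=Fp-\omega,\qquad \dot r^2=\omega^2-V_L\mathsf L^2,\qquad \ddot r=-\tfrac12V_L'\mathsf L^2,\qquad \dot p=-\tfrac12F'p^2+r^{-3}\mathsf L^2 .
\]
Choose $\delta_0$ so that $F'>0$ and $V_L'>0$ for $|r-r_+|\le\delta_0$, and work in $r\ge r_+-\delta_0$. Put $\phi=\frac{r-\alpha}{2(r+\alpha)}$. Then
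\[
(\omega-\phi\dot r)^{\displaystyle\cdot}=-\phi'\dot r^2+\tfrac12\phi V_L'\mathsf L^2\le0,
\]
and this is at most $-c(\dot r^2+\mathsf L^2)$ for $|r-r_+|\le\delta_0$.

Let $\chi(r)\ge0$ equal one for $r\le r_++\delta_0/2$ and vanish for $r\ge r_++\delta_0$. On the support of $\chi'$ we have $p\le C(|\dot r|+\mathsf L)$. Hence $(\chi p)^{\displaystyle\cdot}\le C(\dot r^2+\mathsf L^2)$ for $|r-r_+|\le\delta_0$. For large $C_1$, the function
\[
\nu=\chi p+C_1(\omega-\phi\dot r)
\]
is therefore nonincreasing. On $r\ge r_+$ we have $|\dot r|\le\omega$, so $\nu\ge\chi p+C_1\omega/2\ge c|\xi|$. By continuity, such a bound persists slightly inside the horizon.
\end{proof}

\subsection{Transport of polarisations}

There is a unique connection $D$ on the bundle of perturbations such that $\mathcal P-D^\alpha D_\alpha$ has order zero. The leading amplitude of a geometric optics solution of $Lu=0$ is a scalar amplitude for $\Box$ times a polarisation $\mathsf u$, which is $D$-parallel along the rays.

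\begin{lemma}\label{lPol}
There are quadratic forms $S_\epsilon(x,\xi)$ on polarisations, for $0<\epsilon\le1$ and $\xi$ null, with the following properties. They are homogeneous of degree zero in $\xi$, uniformly smooth, increasing in $\epsilon$, and satisfy $S_\epsilon(\mathsf u)\ge c\epsilon^4|\mathsf u|^2$. If $k\ge1$ and $\mathsf u$ is parallel along a null geodesic, then
\begin{equation}\label{pol}
\frac d{dt}\big(\nu^{2k}S_\epsilon(\mathsf u)\big)\le C\epsilon\,\nu^{2k}S_\epsilon(\mathsf u).
\end{equation}
\end{lemma}
\begin{proof}
Since $\mathcal P$ is formally self-adjoint, uniqueness of $D$ shows that $D$ preserves $\mathfrak m$. Let
\[
e(\xi)(X,\theta)=\big(\xi\otimes X^\flat+X^\flat\otimes\xi,\ (A_b(X)+\theta)\xi\big)
\]
be the symbol of $\mathcal G$, which is injective. By \eqref{inter}, $\mathcal G$ maps geometric optics solutions for $\Box$ to geometric optics solutions for $\mathcal P$. So $e(\xi)c$ is parallel along the geodesic for every constant vector $c\in\mathbb R^{n+2}$.

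It follows that the range $W_1$ of $e(\xi)$ is parallel, as is its $\mathfrak m$-orthogonal complement
\[
W_2=\{(h,a):(h_{\mu\nu}-\tfrac12g_{\mu\nu}\operatorname{tr}h)\xi^\nu=0,\ a_\nu\xi^\nu=0\}.
\]
Because $\xi$ is null, $W_1\subset W_2$. The quotient $W_2/W_1$ consists of the trace-free symmetric tensors and the vectors on the Euclidean space $\xi^\perp/\xi$. On this quotient $\mathfrak m$ is positive definite.

Using Euclidean orthogonal complements, write $\mathsf u=e(\xi)c+\mathsf u_2+\mathsf u_3$, with $\mathsf u_2\in W_2\ominus W_1$ and $\mathsf u_3\perp W_2$. Define
\[
|\mathsf u|_1=\nu|c|,\qquad |\mathsf u|_2^2=\mathfrak m(\mathsf u_2,\mathsf u_2),\qquad |\mathsf u|_3=\nu^{-1}|e(\xi)^*\mathsf u| .
\]
The sum of their squares is comparable to $|\mathsf u|^2$. For a parallel $\mathsf u$, the vector $e(\xi)^*\mathsf u$ is constant. The class of $\mathsf u_2$ in $W_2/W_1$ is parallel up to an error $O(|\mathsf u|_3)$. Finally, $\nu\,dc/dt=O(|\mathsf u|_2+|\mathsf u|_3)$. Since $\nu^{k-1}$, $\nu^k$ and $\nu^{k+1}$ are nonincreasing, the quantities $Y_j=\nu^k|\mathsf u|_j$ satisfy
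\[
\tfrac d{dt}Y_3^2\le0,\qquad \tfrac d{dt}Y_2^2\le CY_2Y_3,\qquad \tfrac d{dt}Y_1^2\le CY_1(Y_2+Y_3).
\]
Put $S_\epsilon(\mathsf u)=|\mathsf u|_3^2+\epsilon^2|\mathsf u|_2^2+\epsilon^4|\mathsf u|_1^2$. The Cauchy--Schwarz inequality gives \eqref{pol}.
\end{proof}

\subsection{The top order estimate}

We now quantise these forms, taking $\epsilon$ proportional to $1/t$.

\begin{proposition}\label{pTop}
There is a $k_*=k_*(n)$ with the following property. Let $u$ solve \eqref{nonlin} on $[0,T]$, with $\|U(t)\|_{C^{k_*}}\le\delta\jt^{-\kappa}$ and $\delta$ small. For every integer $s\ge1$ and $t\le T$,
\begin{equation}\label{top}
\sup_{\tau\le t}\|U(\tau)\|_s^2\le C\jt^5\Big(\|U(0)\|_s^2+\int_0^t\delta\langle\tau\rangle^{-\kappa}\|U(\tau)\|_s^2\,d\tau\Big)+C\jt^6\sup_{\tau\le t}\|U(\tau)\|_{s-\frac12}^2 .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Reduction to first order.} Fix $R_0<R_1<R_2<R(r_+)$. Multiply $u$ by a cutoff which vanishes near $|x|=R_0$ and equals one on $|x|\ge R_1$. Extend the coefficients to $\mathbb R^n$, keeping the operator strictly hyperbolic. The cutoff produces a source supported in $|x|\le R_1$.

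Apply $\langle D_x\rangle^s$ to the equation. By the Kato--Ponce and Moser inequalities, the terms $[\langle D_x\rangle^s,w^{\alpha j}]\partial_\alpha\partial_ju$ and $\langle D_x\rangle^s\mathcal Q_1$ are bounded in $L^2$ by $C\delta\jt^{-\kappa}\|U\|_s$.

Next, split into the two half waves of the perturbed metric $g$. Remove the order zero coupling between them by a change of unknown of order $-1$, computed from the stationary operator. These steps involve only operators of order at most one. They use a number $k_*$ of derivatives of $U$ which is independent of $s$. We obtain an unknown $z=(z_+,z_-)$, which equals an elliptic operator of order zero applied to $\langle D_x\rangle^s(\langle D_x\rangle u,\partial_tu)$. In the Weyl quantisation, it satisfies
\begin{equation}\label{z}
\partial_tz=i\Op(\tau)z+\Op(B)z+\mathcal R_1+\mathcal R_2+\mathcal R_3 .
\end{equation}
Here $\tau=\operatorname{diag}(\tau_+,\tau_-)$ consists of the real characteristic roots of $g$, which differ from those of $g_b$ by $O(\delta\jt^{-\kappa})$ in the first order symbol seminorms that we use. The symbol $B$ is block diagonal, of order zero, and depends only on $L$ and $s$. The remainders satisfy
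\[
\|\mathcal R_1\|_{H^{1/2}}\le C\|U\|_{s-\frac12},\qquad \|\mathcal R_2\|_{L^2}\le C\delta\jt^{-\kappa}\|U\|_s,
\]
and $\mathcal R_3$ comes from the cutoff.

\emph{The symmetriser.} For the stationary operator, \eqref{z} must reproduce geometric optics. For a scalar amplitude $\mathsf a$, the density $|\mathsf a|^2|g_b^{t\alpha}\xi_\alpha|\sqrt{-g_b}\,dx$ is transported by the rays, and $z$ contains $s+1$ derivatives of $u$. So, up to a phase, the solutions of $dz/dt=Bz$ along a ray are $z=\rho(x,\xi)\mathsf u$. Here $\mathsf u$ is parallel, and $\rho$ is a positive elliptic symbol of order $s+\frac12$.

Let $\psi(|x|)$ be nondecreasing, zero near $|x|\le R_1$, and one near $|x|\ge R_2$. It does not increase along rays, because $r$ decreases inside the horizon. On each half wave, define
\[
S=\psi\,\rho^{-2}\nu^{2s+1}S_{\epsilon(t)},\qquad \epsilon(t)=\frac{\epsilon_1}{1+t},
\]
cut off at low frequency. On the past cone we use $\xi\mapsto-\xi$. This symbol is bounded in $S^0_{1,0}$ uniformly in $t$, and $\partial_tS\le0$. Choose $\epsilon_1$ so that $C\epsilon_1\le1$ in \eqref{pol}. If $H$ is the derivative along the rays of $g_b$, then, at high frequency,
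\[
\partial_tS+HS+SB+B^*S\le\frac{S}{1+t}.
\]

Put $\mathsf e(t)=\langle\Op(S)z,z\rangle$. Replacing the rays of $g_b$ by those of $g$ costs $C\delta\jt^{-\kappa}\|U\|_s^2$. The term $\mathcal R_3$ is of lower order, since $S$ vanishes near the support of the cutoff source. The sharp G\aa rding inequality for systems now gives
\[
\mathsf e'\le\frac{\mathsf e}{1+t}+C\|U\|_{s-\frac12}^2+C\delta\jt^{-\kappa}\|U\|_s^2 .
\]
It also gives
\[
\|U(t)\|^2_{(H^{s+1}\times H^s)(|x|\ge R_2)}\le C\jt^4\big(\mathsf e(t)+C\|U(t)\|^2_{s-\frac12}\big).
\]
Integrating the first inequality and substituting in the second proves \eqref{top} for the norm over $|x|\ge R_2$.

\emph{The interior.} In $R_0\le|x|\le R_2$, the radius decreases at a definite rate along all future causal curves of $g$. So there is a fixed $T_0$ such that $\{t\}\times\Sigma$ lies in the domain of dependence of $\{t-T_0\}\times\{|x|\ge R_2\}$. The local energy estimate over a time $T_0$, with Moser's inequalities, bounds $\|U(t)\|_s$ by the norm over that set. For $t\le T_0$, it bounds $\|U(t)\|_s$ by $C\|U(0)\|_s$.
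\end{proof}

\section{Linear Decay Estimates}\label{sLinear}

In this section, all fields are invariant under an admissible group. We first bound the resolvent, then prove local decay, and finally obtain global estimates by comparison with Minkowski space.

Let $L(\sigma)$ and $V(\sigma)$ be the results of replacing $\partial_t$ by $-i\sigma$, and let $\mathsf R(\sigma)=(-\Delta-\sigma^2)^{-1}$ on $\mathbb R^n$. We use the norms
\[
\sn v_{s,m}=\sum_{j+|\alpha|\le s}\js^j\|\jx^m\partial_x^\alpha v\|_{L^2}.
\]
Let $\mathsf E$ be an $O(n)$ equivariant extension operator from $\Sigma$ to $\mathbb R^n$, defined by reflection across the boundary. Then $\mathsf K=\mathsf E\Delta-\Delta\mathsf E$ loses two derivatives and acts only within a compact set.

\subsection{Resolvent estimates}

\begin{lemma}\label{lFree}
If $j+3\le m<n/2$, then $\sn{\partial_\sigma^j\mathsf R(\sigma)f}_{s,-m}\le C\sn f_{s,m}$ for $\im\sigma\ge0$, and this operator is norm continuous up to the real axis.
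\end{lemma}
\begin{proof}
The kernel of $|D_x|^{-1}\sin(t|D_x|)$ is $O(t^{1-n})$ for $|x|,|y|\le t/4$, and its norm on $L^2$ is at most $t$. So its norm from $\jx^{-m}L^2$ to $\jx^mL^2$ is $O(\jt^{1-m})$. Multiply by $t^je^{i\sigma t}$ and integrate over $t>0$.
\end{proof}

\begin{lemma}\label{lMicro}
There is an $s_*$ with the following property. Let $s\ge s_*$, $0<\im\sigma\le C_0$ and $v\in H^s(\Sigma)$. There is a $\sigma_0$ such that
\begin{align}
\sn v_{s,-3}&\le C\sn{L(\sigma)v}_{s,3}&&\text{if }|\sigma|\ge\sigma_0,\label{high}\\
\sn v_{s,-3}&\le C\sn{L(\sigma)v}_{s,3}+C\sn v_{s-1,-4}&&\text{if }|\sigma|\le\sigma_0.\label{low}
\end{align}
For $\im\sigma>0$, the operators $L(\sigma):\{v\in H^s:L(0)v\in H^{s-1}\}\to H^{s-1}$ form a holomorphic Fredholm family of index zero.
\end{lemma}
\begin{proof}
We combine the following published estimates for principally scalar systems, in the same way as in \cite[\S4]{HHV}. Put $h=|\sigma|^{-1}$ and $P=h^2L(\sigma)$. Norms are semiclassical Sobolev norms, and errors $O(h^\infty)\|v\|$ are omitted. The sign of $\im\sigma$ is favourable for propagation towards the future.
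\begin{enumerate}
\item[(a)] \emph{The horizon} \cite[\S2]{Va}. At a radial source at fibre infinity, $v$ is bounded microlocally by $Ch^{-1}\|Pv\|$, provided $s$ exceeds a threshold fixed by the first order terms. The conormal bundle of $r=r_+$ is such a source, since $F'(r_+)>0$.
\item[(b)] \emph{Infinity} \cite{VZ}. For a short range perturbation of the flat operator and $v\in L^2$, the incoming part of $\jx^{-1}v$ is bounded by $Ch^{-1}\|\jx Pv\|$. Bounds for $\jx^{-1}v$ propagate into the outgoing radial set.
\item[(c)] \emph{Propagation} \cite[Appendix E]{DZ}. The elliptic estimate holds off the characteristic set. Microlocal bounds propagate forward along bicharacteristics, and through the hyperbolic region $r<r_+$, at the cost of $Ch^{-1}\|Pv\|$.
\item[(d)] \emph{Trapping} \cite[Theorem 1 and Remark (i)]{Dy}. Let the trapped set be compact, symplectic and normally hyperbolic, with smooth orientable tails of codimension one and least expansion rate $\nu_{\min}$. Suppose that, for some Hermitian form, the skew-adjoint part of the subprincipal symbol is less than $\nu_{\min}/2$ on the trapped set. Then near that set $v$ is bounded by $Ch^{-2}\|Pv\|$, plus $Ch^{-1}$ times its norm on a set disjoint from the outgoing tail. For this microlocal form, and for Hermitian forms depending on $\xi$, see \cite[\S4.4]{HVq} and \cite{HiTensor}.
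\end{enumerate}
We check the hypotheses of (d). At energy $\omega=1$, the trapped set is $\{r=\alpha,\ \dot r=0\}$. Its tails are $\dot r=\pm\operatorname{sgn}(r-\alpha)\sqrt{1-V_L(r)/V_L(\alpha)}$. They are smooth, transverse and normally hyperbolic, because the maximum of $V_L$ is nondegenerate. By \eqref{pol}, in the Hermitian form given by a scalar multiple of $S_\epsilon$, amplitudes grow along trapped rays at a rate at most $C\epsilon$. We fix $\epsilon$ so small that the hypothesis holds.

Followed into the past, every null geodesic tends to the source in (a), to the incoming set in (b), or to the trapped set. Thus (a)--(c) bound $v$ off the outgoing tail by $Ch^{-1}\|Pv\|$. Then (d) and (c) bound it everywhere by $Ch^{-2}\|Pv\|$. This is \eqref{high}.

For bounded $\sigma$, the operator $L(\sigma)$ is elliptic on $r>r_+$. The non-semiclassical versions of (a) and (c) give \eqref{low} with the error $\sn v_{s-1,-3}$. They also show that solutions with smooth sources are smooth. To improve the weight, write
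\begin{equation}\label{rep}
\mathsf Ev=\mathsf R(\sigma)\phi,\qquad \phi=\mathsf E\big(L(\sigma)v-V(\sigma)v\big)+\mathsf Kv .
\end{equation}
Lemma \ref{lFree} bounds $\sn v_{0,-3}$ by $C\sn{L(\sigma)v}_{0,3}+C\sn v_{2,-4}$, and interpolation gives \eqref{low}.

For $\im\sigma>0$, the operator is also elliptic at infinity, so the Fredholm property follows from \cite[\S2]{Va}. The energy estimate makes $L(\sigma)$ invertible for large $\im\sigma$, so the index is zero.
\end{proof}

To allow for the zero modes, choose an $O(n)$ invariant linear map $\ell$, given by pairing with two test functions, such that $\ell(\dot\Phi(\beta))=\beta$. For $\gamma\in\mathbb C^2$, put
\[
L_1(\sigma)\gamma=\frac i\sigma\big(L(\sigma)-L(0)\big)\dot\Phi(\gamma).
\]
This is affine in $\sigma$, and is a symbol of order $2-n$ in $x$.

\begin{proposition}\label{pRes}
For $s\ge s_*$, $0<\im\sigma\le C_0$ and $v\in H^s$,
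\begin{equation}\label{res}
\sn v_{s,-3}+\js^{s-1}|\gamma|\le C\sn{L(\sigma)v+L_1(\sigma)\gamma}_{s,3}+C\js^s|\ell(v)| .
\end{equation}
In particular, $L(\sigma)$ is invertible for $\im\sigma>0$.
\end{proposition}
\begin{proof}
For $|\sigma|\ge\sigma_0$, apply \eqref{high} to $u=v+\frac i\sigma\dot\Phi(\gamma)$, and use $\frac i\sigma\gamma=\ell(u)-\ell(v)$.

Suppose that \eqref{res} fails for bounded $\sigma$. Take a sequence $(b_j,\sigma_j,v_j,\gamma_j)$ on which the left side is one and the right side tends to zero. By \eqref{low} and compactness, a subsequence has a limit with $(v,\gamma)\ne0$, $\im\sigma\ge0$ and
\[
L(\sigma)v+L_1(\sigma)\gamma=0,\qquad \ell(v)=0 .
\]
The limit is smooth, and \eqref{rep} passes to the limit, with $\phi\in\jx^{-3}L^2$.

On each harmonic we have a system of ordinary differential equations which is a symbolic short range perturbation of the flat one. The representation \eqref{rep} selects its outgoing solutions if $\sigma\ne0$, and its $O(r^{2-n})$ solutions if $\sigma=0$.

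If $\sigma\ne0$, each harmonic of $v+\frac i\sigma\dot\Phi(\gamma)$ is therefore a mode of $L$, and vanishes by theorem \ref{tModes}. Applying $\ell$ gives $\gamma=0$, and so $v=0$. If $\sigma=0$, then $L(v+t\dot\Phi(\gamma))=0$. Theorem \ref{tModes} gives $\gamma=0$ and $v=\dot\Phi(\beta)$, and then $\beta=\ell(v)=0$. Both cases are contradictions.

Finally, if $L(\sigma)u=0$, apply \eqref{res} with $v=u-\dot\Phi(\ell(u))$ and $\gamma=-i\sigma\ell(u)$. This gives $u=0$, and the index is zero.
\end{proof}

\subsection{Local decay}

\begin{proposition}\label{pLocal}
Let $J\ge2$, $m=J+3<n/2-2$ and $s\ge s_*$. If $Lu=0$, there is a $\beta$, depending linearly on the data, such that
\begin{equation}\label{local}
|\beta|+\jt^{J-1}\|U(t)-\dot\Phi(\beta)\|_{s,-m}\le C\|U(0)\|_{s+4J+2,m}.
\end{equation}
\end{proposition}
\begin{proof}
Put $s'=s+4J+2$. Let $\chi(t)$ vanish for $t\le0$ and equal one for $t\ge1$. Then $f=L(\chi u)$ is supported in $0\le t\le1$, and the space-time $H^{s'}$ norm of $\jx^mf$ is bounded by the right side of \eqref{local}. Put
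\[
\beta(t)=\ell(\chi u),\qquad v=\chi u-\dot\Phi(\beta(t)),\qquad \gamma=\beta' .
\]
We use the same letters for the Fourier--Laplace transforms. They satisfy $L(\sigma)v+L_1(\sigma)\gamma=f$ and $\ell(v)=0$. By proposition \ref{pRes}, they extend holomorphically to $\im\sigma>0$. As in \eqref{rep},
\begin{equation}\label{phi}
\mathsf Ev=\mathsf R\phi,\qquad \phi=\mathsf E(f-L_1\gamma-Vv)+\mathsf Kv .
\end{equation}

Writing $(j)$ for $\partial_\sigma^j$, we claim that, for $j\le J$ and $0<\im\sigma\le C_0$,
\begin{equation}\label{ind}
\sn{v^{(j)}}_{s'-4j,-m}+\js^{s'-4j-1}|\gamma^{(j)}|+\sn{\phi^{(j)}}_{s'-4j-2,m}\le C\sum_{i\le j}\sn{f^{(i)}}_{s',m}.
\end{equation}
Since $2m\le n-2$, the operator $V$ maps the weight $-m$ to the weight $m$. So the bound for $\phi^{(j)}$ follows from \eqref{phi} and the bounds for $v^{(i)}$ and $\gamma^{(i)}$ with $i\le j$. The case $j=0$ is then \eqref{res}.

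For the inductive step, put $y_j=\sum_{i<j}\binom ji\mathsf R^{(j-i)}\phi^{(i)}$. By lemma \ref{lFree}, $\sn{y_j}_{s'-4j+2,-m}$ is already bounded. On $\Sigma$, the function $y=v^{(j)}-y_j$ equals $\mathsf R\phi^{(j)}$. Differentiating \eqref{phi} therefore gives
\[
L(\sigma)y+L_1\gamma^{(j)}=f^{(j)}-jL_1^{(1)}\gamma^{(j-1)}-jV^{(1)}v^{(j-1)}-Vy_j,\qquad \ell(y)=-\ell(y_j).
\]
Applying \eqref{res} with index $s'-4j$ proves the claim.

The bounds \eqref{ind} are uniform as $\im\sigma\to0$. By the Paley--Wiener and Plancherel theorems, $\jt^J\jx^{-m}v$ lies in $H^{s+2}$ of space-time, and $\jt^J\gamma$ lies in $H^{s+1}(\mathbb R)$. So $\beta(t)$ converges to a limit $\beta$ at the rate $t^{1/2-J}$. Restricting to time slices gives \eqref{local}.
\end{proof}

\subsection{Global estimates}

The first estimate below allows growth, but its exponents do not depend on $n$. The second gives decay, at the cost of more derivatives.

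\begin{proposition}\label{pGlobal}
There is a $K=K(n)$ with the following property. If $Lu=0$ and $s\ge s_*$, then
\begin{equation}\label{grow}
\|U(t)\|_s\le C\jt^4\|U(0)\|_{s+12},
\end{equation}
and there is a $\beta$, depending linearly on the data, with
\begin{equation}\label{disp}
|\beta|+\jt^\kappa|U(t)-\dot\Phi(\beta)|_{s,3}\le C|U(0)|_{s+K,3/2}.
\end{equation}
\end{proposition}
\begin{proof}
Let $u_0$ solve the flat wave equation on $\mathbb R^n$ with data $\mathsf EU(0)$. We use the two equations
\begin{equation}\label{two}
L(u-u_0)=-Vu_0,\qquad (\partial_t^2-\Delta)\mathsf Eu=-\mathsf EVu+\mathsf Ku .
\end{equation}
In each part of the proof we normalise the data to have norm one.

For \eqref{grow}, we have $\|U_0(t)\|_{s+12}\le C\jt$. So $\jx^5Vu_0$ is $O(\jt)$ in $H^{s+11}$. Duhamel's formula and \eqref{local} with $J=2$ give $\|U(t)\|_{s+1,-5}\le C\jt^2$. The source in the second equation of \eqref{two} is then $O(\jt^2)$ in $H^s$. The flat energy estimate gives \eqref{grow}.

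For \eqref{disp}, recall the flat dispersive estimate
\begin{equation}\label{flat}
|U_0(t)|_{s,3}\le C\jt^{-(n-1)/6}|U_0(0)|_{s+n,3/2}.
\end{equation}
It follows by interpolating the dyadic $L^1\to L^\infty$ and $L^2$ bounds, and the low frequencies are summable for $n>5$. Take $m=\lfloor n/4\rfloor$ and $J=m-3$. By H\"older's inequality, $L^3\subset\jx^mL^2$ and $\jx^{-m}L^2\subset L^{3/2}$. Hence $\jx^mVu_0$ is $O(\jt^{-(n-1)/6})$ in a high Sobolev norm.

We apply Duhamel's formula and \eqref{local} to the first equation in \eqref{two}. The coefficients of the zero modes are integrable in time. Let $\beta$ be their integral over $[0,\infty)$. The tail of this integral is $O(\jt^{1-(n-1)/6})$, and $(n-1)/6-1\ge\kappa$. So $\tilde u=u-\dot\Phi(\beta)$ satisfies
\[
\|\tilde U(t)\|_{s+n+1,-m}\le C\jt^{-\kappa}
\]
if $K$ is large enough.

Since $L\tilde u=0$, the second equation in \eqref{two} holds for $\tilde u$. Its source is $O(\jt^{-\kappa})$ in $W^{s+n,3/2}$, and its data are bounded in $|\cdot|_{s+n,3/2}$. Duhamel's formula and \eqref{flat} give \eqref{disp}.
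\end{proof}

\section{Nonlinear Stability}\label{sNonlinear}

We now combine the decay estimate with the top order estimate. The parameter $b$ is chosen afresh at each final time.

\begin{proof}[Proof of theorem \ref{main}]
Fix $s_0\ge s_*+k_*+n$. The index $s$ in the theorem will be much larger than $s_0$. The Cauchy data for \eqref{reduced} constructed in section \ref{sEq} are $G$-invariant, and hence so is the solution. Since $\jx^{-n/4}\in L^6$, the data satisfy
\begin{equation}\label{init}
\|\Phi(0)-\Phi_{b_0}\|_s+|\Phi(0)-\Phi_{b_0}|_{s,3/2}\le C\varepsilon .
\end{equation}

Let $\delta=C_1\varepsilon$, with $C_1$ large. Call $T$ \emph{good} if the solution exists on $[0,T]$ and there is a $b$ for which $u=\Phi-\Phi_b$ satisfies, on $[0,T]$,
\begin{equation}\label{boot}
|b-b_0|\le\delta,\qquad |U(t)|_{s_0,3}\le\delta\jt^{-\kappa},\qquad \|U(t)\|_s\le\delta\jt^{82}.
\end{equation}
By local existence, small times are good, and the set of good times is closed. We will show that, for a good $T$, there is a $b'$ for which \eqref{boot} holds with $\delta$ replaced by $C(\varepsilon+\delta^{3/2})$. The constant $C$ will not depend on $T$ or $C_1$. For $C_1$ large and $\varepsilon$ small, every $T$ is then good.

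\emph{Step 1: the nonlinear terms.} We interpolate between the last two bounds in \eqref{boot}. If $s$ is large enough, then
\[
|U(t)|_{s_0+K+n,3}\le C\delta\jt^{-3\kappa/4}.
\]
By Sobolev embedding, this also controls $U$ in $C^{s_0+K+2}$. Since $\mathcal Q$ is quadratic and $L^3\cdot L^3\subset L^{3/2}$,
\begin{equation}\label{quad}
\|\mathcal Q(t)\|_{W^{s_0+K,3/2}}\le C\delta^2\jt^{-3\kappa/2}.
\end{equation}

\emph{Step 2: the new parameter.} By \eqref{init} and Taylor's theorem, $U(0)=\dot\Phi(b_0-b)+O(\varepsilon+\delta^2)$ in $|\cdot|_{s_0+K,3/2}$. The first term is itself a stationary solution of $Lu=0$. We apply \eqref{disp} to the remainder and, through Duhamel's formula, to $\mathcal Q$ on $[0,T]$. Since $3\kappa/2-1\ge\kappa$, we obtain
\[
U(t)=\dot\Phi(\beta)+\tilde U(t),\qquad |b+\beta-b_0|+\jt^\kappa|\tilde U(t)|_{s_0,3}\le C(\varepsilon+\delta^2)
\]
for $t\le T$, with $\beta$ independent of $t$. Comparing with \eqref{boot} at $t=T$ shows that $|\beta|\le C\delta\langle T\rangle^{-\kappa}$.

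Put $b'=b+\beta$ and $u'=\Phi-\Phi_{b'}$. Then $U'=\tilde U+O(|\beta|^2)$, and so
\begin{equation}\label{improved}
|b'-b_0|+\jt^\kappa|U'(t)|_{s_0,3}\le C(\varepsilon+\delta^2).
\end{equation}
We also have $\|U'(0)\|_s\le C(\varepsilon+\delta^2)$ and $\|U'(t)\|_s\le C\delta\jt^{82}$.

\emph{Step 3: the top order norm.} We now use \eqref{nonlin} for the background $b'$. Put
\[
Y(t)=\sup_{\tau\le t}\|U'(\tau)\|_s,\qquad y(t)=\sup_{\tau\le t}\|U'(\tau)\|_{s-13},\qquad I=\varepsilon+\delta^{3/2}.
\]
Moser's inequality and \eqref{improved} give $\|\mathcal Q\|_{H^{s-1}}\le C\delta^2\jt^{82-\kappa}$. So \eqref{grow} and Duhamel's formula give
\[
y(t)\le C\jt^4I .
\]
Since $n\ge1400$, we have $\kappa>2\cdot82+1$. The integral in \eqref{top} is therefore at most $C\delta^3$. Interpolating in the last term of \eqref{top}, we find
\[
Y\le C\jt^{5/2}I+C\jt^3\,Y^{25/26}y^{1/26}.
\]
By Young's inequality,
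\[
Y\le C\jt^{5/2}I+C\jt^{78}y\le C\jt^{82}I .
\]
Together with \eqref{improved}, this is the required improvement of \eqref{boot}.

\emph{Step 4: conclusion.} The solution is global, and solves \eqref{EM} by section \ref{sEq}. Let $T\to\infty$ along a sequence on which the parameters converge. Then \eqref{boot} holds for all $t$ with the limiting $b$. Sobolev embedding, and the equation for $\partial_t^2u$, give the stated decay.

The metric is uniformly close to $g_b$. So the inner boundary is spacelike, and $|x|$ decreases along all future causal curves in a fixed collar of it. No causal curve from this collar reaches infinity.

Finally, fix a large $R_*$, and consider a causal geodesic in $|x|\ge R_*$ with tangent $\xi$. Its energy $\omega=-g(\xi,\partial_t)$ is comparable to $\xi^t$, and
\[
\Big|\frac{d}{dt}\log\omega\Big|\le C\|\partial_tg\|_{L^\infty}\le C\varepsilon\jt^{-\kappa}.
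\]
If $\omega=1$ initially, the affine parameter is therefore comparable to the elapsed time. Geodesics which remain in $|x|\ge R_*$ are future complete. An ingoing null geodesic starting at radius $\rho$ has affine length at least $c(\rho-R_*)$, uniformly in its starting time. This is the completeness of future null infinity.
\end{proof}

\end{document}
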